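# Distinct knots can share any two Dehn surgeries, and arbitrarily many more

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayden, Piccirillo and Wakelin proved that for every rational slope there are two distinct knots with the same surgery. We show that two distinct knots can share any two prescribed surgeries, together with any finite set of surgeries of slope $1/k$. In particular, there is no bound on the number of surgeries that distinct knots can share. We also show that every rational slope is shared by arbitrarily many hyperbolic knots.

## 1. Introduction

Write $K(t)$ for $t$-surgery on a knot $K\subset S^3$, and $\cong$ for orientation-preserving diffeomorphism. Knots are *distinct* if they are not isotopic as unoriented knots. Knots $K,K'$ *share* the slope $t$ if $K(t)\cong K'(t)$.

To my knowledge, the best previous results are these.

- **One prescribed slope.** Every $r\in\mathbb Q$ is shared by a pair of distinct knots (Hayden–Piccirillo–Wakelin [HPW]). This settled a conjecture of Gordon.
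- **Many knots.** Every integer slope is shared by infinitely many knots [O, AJLO]. Arbitrarily large finite families go back to Brakes [Br] and Kawauchi [K2], for slopes $p/q$ with $p\equiv\pm1 \pmod q$.
- **Many slopes.** The record is four. Kegel and Piccirillo [KP] found distinct knots sharing $n+1,n+2,n+3,2n+2$ for each integer $n$ with $|n|\ge2$. They conjectured that the number of shared slopes is unbounded, and asked whether every finite set of slopes can be shared.

Put $S_n=\{1/k:0<|k|\le n\}$. We prove the following.

**Theorem 1.** For all $r,s\in\mathbb Q$ and $n\ge1$, there are distinct knots $K,K'$ with $K(t)\cong K'(t)$ for every $t\in\{r,s\}\cup S_n$.

**Theorem 2.** For all $r\in\mathbb Q$ and $N\geq 2$, there are $N$ pairwise distinct hyperbolic knots whose $r$-surgeries are the same oriented hyperbolic manifold.

**Theorem 3.** For all $n$ and $N$, there are $N$ pairwise distinct knots that share every slope in $S_n$.

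Theorems 1 and 2 each strengthen the theorem of [HPW]. Theorems 1 and 3 prove that the number of shared slopes is unbounded. The numbered conjecture in [KP] asks further that the shared slopes be integers, and we do not settle that version.

The finiteness in these statements is necessary. For $|q|>22$, only finitely many hyperbolic knots have a given $p/q$-surgery [CL, Corollary 4.5]. For a fixed knot $K$ and large $|k|$, no other knot shares $1/k$ with $K$ [La].

**Method.** Section 2 shows how to remove unwanted symmetries from a 3-manifold while keeping a given finite group action and the fillings that yield $S^3$. The use of modifications that vanish after any one meridional filling comes from Kawauchi's imitation theory [K1, K2]. We apply this to exteriors of parallel copies of a dual knot, which generalise the dual-knot construction of [HPW]. The slopes $1/k$ are then added one at a time by splicing with the Borromean rings.

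### Standard facts

Manifolds are smooth and oriented, and $E(C)$ denotes the exterior of a knot $C\subset S^3$.

**(Splicing.)** To splice $C$ along a framed knot $J\subset M$, replace a tubular neighbourhood of $J$ by $E(C)$, exchanging meridians and longitudes. This does not change $H_1(M)$. If $J$ bounds a disc inducing its framing, the result is diffeomorphic to $M$ by a map that is the identity away from the disc.

**(JSJ.)** The JSJ tori of a compact irreducible manifold with incompressible toral boundary are unique up to isotopy. Suppose such manifolds, none of them $T^2\times I$, are glued along boundary tori, with a hyperbolic JSJ piece on at least one side of each gluing torus. Then the result is irreducible with incompressible boundary, and its JSJ pieces are those of the parts. See [Bu] for the case of link exteriors.

**(Group rings.)** Groups of links in $S^3$ are left-orderable [HS, BRW], so their integral group rings have no zero divisors.

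## 2. Removing unwanted symmetries

Let $L=L_1\cup\dots\cup L_m$ be a link in a closed connected 3-manifold $Y$. Let $G$ be a finite group of orientation-preserving diffeomorphisms of $(Y,L)$, no nontrivial element of which fixes a component of $L$ pointwise. We call an invariant exterior $W$ of $L$ a *$G$-exterior*. Its boundary tori are $\partial_j$, with meridians $\mu_j$.

A *filling* $f$ is a choice of slopes on some, possibly none, of the tori $\partial_j$. Write $\iota_f:W\to W(f)$ for the inclusion into the filled manifold. Call $f$ *admissible* if:

- **(a)** $W(f)$ is the exterior of a nonempty link $L_f\subset S^3$ whose meridians are the $\mu_j$ on the unfilled tori;
- **(b)** each of $\mu_1,\dots,\mu_m$ is nonzero in the free abelian group $H_1(W(f))$.

A *modification* of $W$ is a $G$-exterior $W^*$ with the same boundary, meridians and boundary action, such that:

- **(M1)** for every $j$, the identity of $\partial W\setminus\partial_j$ extends to $W^*(\mu_j)\cong W(\mu_j)$;
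- **(M2)** there is an isomorphism $H_1(W^*)\to H_1(W)$ commuting with the maps from $H_1(\partial W)$.

Admissible fillings remain admissible after modification. The Seifert longitudes and linking numbers of $L_f$ are unchanged.

**Proposition 4.** Let $\mathcal F$ be a finite set of admissible fillings of a $G$-exterior $W$. There is a modification $W^*$ with the following properties for all $f,f'\in\mathcal F$.

1. $W^*(f)$ is irreducible and has incompressible boundary.
2. For every diffeomorphism $\Phi:W^*(f)\to W^*(f')$, there are $g\in G$ and a diffeomorphism $\Psi:W(f)\to W(f')$, equal to $\Phi$ on the boundary, such that $\Psi\iota_f$ and $\iota_{f'}g$ induce conjugate homomorphisms $\pi_1W\to\pi_1W(f')$.

The proof uses equivariant linking numbers. Let $J,U$ be disjoint null-homotopic oriented knots in a connected 3-manifold $M$, with lifts $\tilde J,\tilde U$ to the universal cover. Set
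$$\ell(J,U)=\sum_{a\in\pi_1M}\operatorname{lk}(\tilde J,a\tilde U)\,a\ \in\ \mathbb Z[\pi_1M].$$
Changing $\tilde J$ multiplies this on the left by a group element, and changing $\tilde U$ multiplies it on the right. Changes of orientation affect only the sign.

If $U$ bounds a disc, then $\pi_1(M\setminus U)=\pi_1M*\langle y\rangle$, where $y$ is a meridian. If $J$ represents $\prod_l a_ly^{e_l}a_l^{-1}$ with $a_l\in\pi_1M$, then
$$\ell(J,U)=\sum_l e_la_l. \tag{$*$}$$
In particular, in this situation $\ell$ is natural under embeddings of $M$ in other 3-manifolds.

*Proof of Proposition 4.*

**Step 1: an auxiliary link.** Let $\gamma_1,\dots,\gamma_k$ generate $\Gamma=\pi_1W$, and choose representatives $\mu_j\in\Gamma$. Choose a small disc $D\subset W$ with pairwise disjoint $G$-translates, and put $U=\partial D$. In $\Gamma*\langle y\rangle$, with $[a,z]=aza^{-1}z^{-1}$, define
$$z_0=[\mu_1,[\mu_2,\dots,[\mu_m,y]\dots]],\qquad z_i=z_0\,\gamma_iz_0^2\gamma_i^{-1}\quad(1\le i\le k).$$

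We represent each $z_i$ by a knot $J_i$. Take a star-shaped tree in $Y$ whose edges end on $L\cup U$. Each edge determines a lasso, which follows the edge, circles a meridian, and returns. Choose the edges so that the lassos represent $y,\mu_1,\dots,\mu_m$ and, when $i\geq1$, also their conjugates by $\gamma_i$.

The points of $Y$ with nontrivial stabiliser form a graph meeting $L$ in a finite set. By general position, we may therefore assume that all translates of all the trees are pairwise disjoint. We also choose the trees to miss $gD$ for $g\ne1$.

A thin neighbourhood $B_i$ of the $i$th tree is a ball meeting $L\cup U$ in a trivial tangle. Identify this pair with $(D^2,\text{finite set})\times[0,1]$. The lassos freely generate the fundamental group of the tangle complement. Write $z_i$ in these generators, using the conjugated lassos for the factor $\gamma_iz_0^2\gamma_i^{-1}$.

Represent this word by a loop $\varphi$ in the punctured disc, meeting $\partial D^2$ only at its base point. Let $J_i$ be the graph of $\varphi$, closed up by the vertical segment over the base point and pushed into the interior of $B_i$.

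If we delete the strands of any one component $L_j$, the word becomes trivial. A homotopy of $\varphi$ gives an isotopy of its graph. Hence
$$J_i\text{ bounds a disc in }B_i\text{ missing }(L\setminus L_j)\cup U,\quad\text{for every }j. \tag{1}$$
We take the neighbourhood of $L$ thin enough that these discs lie in $W(\mu_j)$.

Let $\Lambda=G\cdot(U\cup J_0\cup\dots\cup J_k)$. The group $G$ permutes its components freely. Formula $(*)$ gives
$$\ell(J_i,U)=\theta_i\beta,\qquad \beta=(\mu_1-1)\cdots(\mu_m-1),\quad \theta_0=1,\quad\theta_i=1+2\gamma_i\ \ (i\geq1). \tag{2}$$
Also $\ell(g'J_i,gU)=0$ for $g'\ne g$, because $g'J_i$ misses $gD$.

**Step 2: the link $L_f\cup\Lambda\subset S^3$ is non-split.** Identify $\mathbb Z[H_1(W(f))]$ with the Laurent polynomial ring on the meridians of $L_f$. By (2) and (b), the image of $\ell(gJ_i,gU)$ in this ring is nonzero. It is divisible by $x-1$ for each variable $x$.

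Consider a sphere disjoint from $L_f\cup\Lambda$. It splits $\pi_1W(f)$ as a free product, so each component of $\Lambda$ is null-homotopic on its own side.

If the sphere separated $gJ_i$ from $gU$, then $\ell(gJ_i,gU)$ would vanish. If it separated both from a component of $L_f$ with meridian $x$, then the polynomial would be independent of $x$, up to a unit. That is impossible for a nonzero multiple of $x-1$. Since $L_f$ is nonempty, all components lie on one side.

Thus the exterior $Q_f$ of $L_f\cup\Lambda$ is irreducible with incompressible boundary.

**Step 3: the modification.** Choose $k+2$ hyperbolic knots whose exteriors are pairwise non-homeomorphic and are not JSJ pieces of any $Q_f$. Splice one of them equivariantly along each of the $k+2$ orbits in $\Lambda$. Frame $U$ by $D$, and give $J_i$ its Seifert framing in $B_i$. Call the result $W^*$.

Splicing gives (M2). In $W(\mu_j)$, the knots $gJ_i$ bound disjoint discs missing $G\cdot U$, by (1). So we can undo the splices along them, and then undo those along $G\cdot U$. This gives (M1). Assertion 1 follows from Step 2.

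**Step 4: diffeomorphisms.** By (JSJ), we may isotope $\Phi$ relative to the boundary so that it carries each spliced exterior to one of the same type. It preserves their null-homologous boundary slopes, which are the meridians of $\Lambda$. Hence $\Phi|_{Q_f}$ extends to a diffeomorphism $\Psi:W(f)\to W(f')$ preserving each orbit in $\Lambda$.

Write $\Psi(U)=gU$. Since $\ell(J_i,U)\neq0$ in $W(f)$, and $gJ_i$ is the only translate of $J_i$ that links $gU$, we have $\Psi(J_i)=gJ_i$.

Lift $\Psi\iota_f$ and $\iota_{f'}g$ to the universal covers so that they send $\tilde U$ to the same lift of $gU$. Let $\alpha,\alpha':\Gamma\to\pi_1W(f')$ be the corresponding homomorphisms. Computing $\ell(gJ_i,gU)$ in two ways gives
$$\alpha(\theta_i\beta)=\pm a_i\,\alpha'(\theta_i\beta),\qquad a_i\in\pi_1W(f').$$
For $i=0$ this reads $\alpha(\beta)=\pm a_0\alpha'(\beta)$. Substitute this into the other equations and cancel the nonzero right factor $\alpha'(\beta)$:
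$$a_0+2\alpha(\gamma_i)a_0=\pm\bigl(a_i+2a_i\alpha'(\gamma_i)\bigr).$$
Summing coefficients shows that the sign is $+$. Reducing modulo 2 shows that $a_i=a_0$. Hence $\alpha(\gamma_i)=a_0\alpha'(\gamma_i)a_0^{-1}$ for all $i$. ∎

## 3. Many hyperbolic knots with one common surgery

Call a compact 3-manifold with boundary *simple* if it is irreducible, has incompressible boundary, and all its properly embedded incompressible annuli and tori are boundary-parallel. We use these special cases of two published theorems.

- **Myers [My].** In a compact connected orientable 3-manifold with toral boundary, any nonempty system of disjoint proper arcs is homotopic relative to its endpoints to one with simple exterior.
- **Kawauchi [K1].** Let $\tau$ be a compact proper 1-manifold in a ball $B$, with at least three endpoints. There is another such 1-manifold $\tau^*$, with simple exterior, and a bijection $a\mapsto a^*$ of components such that $(B,\tau^*\setminus a^*)\cong(B,\tau\setminus a)$ for every $a$. (This is an almost identical imitation with hyperbolic exterior.)

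**Lemma 5.** Let $G$ be trivial and $m\ge2$. There is a framed knot $J\subset W$ such that:

1. $1/k$-surgery on $J$ is a modification of $W$ for every $k$;
2. the exterior of $J$ in $W(f)$ is hyperbolic for every filling $f$ that uses none of the slopes $\mu_j$.

*Proof.* By Myers' theorem, choose disjoint arcs joining $\mu_j$ to $\mu_{j+1}$, for $1\le j<m$, with simple exterior. Let $H$ be a regular neighbourhood in $W$ of these arcs and the curves $\mu_j$. Then $H$ is a genus $m$ handlebody, and $\Omega=\overline{W\setminus H}$ is simple.

Attaching 2-handles to $H$ along the $\mu_j$ gives a ball $B$, in which the cocores form a trivial tangle. Apply Kawauchi's theorem to this tangle together with a split unknot. Deleting the closed component of the result leaves a trivial tangle, so we may regard that component as a knot $J\subset H$. Its exterior $Q$ in $H$ is simple, and $J$ bounds a disc after any one 2-handle is attached.

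Give $J$ its Seifert framing in $B$. The discs give (M1). The class of $J$ vanishes in $H_1(H)/\langle\mu_j\rangle$ for $j=1,2$, so $J$ is null-homologous in $H$. This gives (M2).

For assertion 2, write $W(f)=W\cup\bigcup V_j$, where $V_j$ is a solid torus if $\partial_j$ is filled and a collar $T^2\times I$ otherwise. The manifold $R=W(f)\setminus\operatorname{int}H$ is obtained from $\Omega$ by attaching each $V_j$ along an annulus $F_j$ of slope $\mu_j$. The cores of the $F_j$ are homologically independent in the genus $m$ surface $\partial\Omega$.

If $F_j$ is longitudinal in a solid torus $V_j$, attaching $V_j$ does not change $\Omega$, so we ignore these indices. The remaining $F_j$ are incompressible on both sides, since no filling slope is $\mu_j$. Hence $R$ is irreducible.

Suppose $\partial R$ compresses, and choose a compressing disc meeting $\bigcup F_j$ minimally. All intersections are then spanning arcs of the annuli. An outermost subdisc would lie in $\Omega$ or some $V_j$ and cross the core of $F_j$ exactly once. This is impossible: $\Omega$ and $T^2\times I$ have incompressible boundary, and a meridian of a remaining solid torus crosses that core at least twice.

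So the disc misses the $F_j$. It cannot lie in $V_j$, since $\partial V_j\setminus F_j$ is incompressible there. If it lies in $\Omega$, its boundary bounds a disc in $\partial\Omega$. That disc contains no $F_j$, so it lies in $\partial R$, a contradiction. Thus $\partial R$ is incompressible.

Next put an incompressible torus in $R$ in minimal position with respect to $\bigcup F_j$. Any annulus of the torus lying in $\Omega$ is boundary-parallel. It is parallel into a single $F_j$, because different $F_j$ have non-parallel cores, and this contradicts minimality. So the torus misses the $F_j$. It must then lie in a collar $V_j$ and be boundary-parallel.

The exterior of $J$ in $W(f)$ is $R\cup_{\partial H}Q$. It is irreducible, and its boundary and $\partial H$ are incompressible. Since $Q$ has no essential annuli, every incompressible torus can be moved off $\partial H$, and so is boundary-parallel. The exterior is not Seifert fibred, since it has nonempty boundary and contains a closed incompressible surface of genus at least two. It is hyperbolic by Thurston's theorem [Th]. ∎

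**Parallel cores.** Suppose the slopes on the boundary of $V=D^2\times S^1$ are labelled by $\mathbb Q\cup\{\infty\}$. For a round disc $d\subset\operatorname{int}D^2$, transfer the labels to $\partial d\times S^1$ by translation and dilation. Then $(D^2\setminus\operatorname{int}d)\times S^1$ is a product $T^2\times I$ that matches the labels. If the meridian of $V$ has label $t$, then $t$-filling $\partial d\times S^1$ restores $d\times S^1$.

*Proof of Theorem 2.* Let $E$ be a trefoil exterior, and write $E(r)=E\cup V$. Parametrise $V=D^2\times S^1$ so that $\{1\}\times S^1$ does not have slope $0$. Remove $N$ disjoint solid tori $d_j\times S^1$ to obtain $W$. Let $\mu_j$ be the slope $\infty$ on $\partial_j$, and let $G$ be trivial.

Let $f_i$ fill every torus except $\partial_i$ with slope $r$. Then $W(f_i)\cong E$, respecting labels. For $j\ne i$, the class of $\mu_j$ is a nonzero multiple of that of $\{1\}\times S^1$, which is nonzero in $H_1(E)$. So each $f_i$ is admissible.

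Apply Proposition 4 and put $X_i=W^*(f_i)$. If $X_i\cong X_j$ with $i\neq j$, then $\iota_{f_i}$ and $\iota_{f_j}$ have the same kernel on $\pi_1W$. But the slope $r$ on $\partial_j$ lies in the first kernel and not in the second, because $\partial E$ is incompressible. Hence the $X_i$ are pairwise different.

Now apply Lemma 5 to $W^*$, and let $W_k$ be the result of $1/k$-surgery on $J$. Each $W_k(f_i)$ is the exterior of a knot in $S^3$, and $r$-surgery on each of these knots gives $W_k(r,\dots,r)$. For large $k$, Thurston's hyperbolic Dehn surgery theorem shows that all these manifolds are hyperbolic, with the core of the surgery on $J$ as unique shortest closed geodesic.

Suppose that $W_k(f_i)\cong W_k(f_j)$ for some $i\ne j$ and infinitely many $k$. For each large such $k$, Mostow rigidity gives a diffeomorphism between the exteriors of $J$ in $X_i$ and $X_j$ that preserves the slope $1/k$ on $J$. These exteriors are hyperbolic, so there are only finitely many possible actions on slopes. One diffeomorphism therefore fixes infinitely many slopes on $J$, and hence all of them. It extends to $X_i\cong X_j$, a contradiction. So the $N$ knots are distinct for large $k$. ∎

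## 4. Two building blocks

A *block* is the exterior $P$ of a non-split oriented two-component link in $S^3$ with unknotted components and linking number zero. Its boundary tori are denoted $\partial_{\rm in}$ and $\partial_{\rm out}$, and carry their meridian–longitude bases. We write $P(t)$ for the $t$-filling of $\partial_{\rm in}$.

A *sign pair* of $P$ is a pair $(\sigma_{\rm in},\sigma_{\rm out})\in\{\pm1\}^2$ such that some orientation-preserving self-diffeomorphism preserves each boundary torus and acts on its first homology by the given sign.

A manifold bounded by one torus is *reversible* if it has an orientation-preserving self-diffeomorphism acting by $-1$ on the first homology of that torus. Thus $E(C)$ is reversible exactly when the knot $C$ is invertible.

**Lemma 6.** There is a block $A$ whose only sign pair is $(+,+)$.

*Proof.* Apply Proposition 4 to the exterior of the two-component unlink, with $G$ trivial and the empty filling. The result is a block by (M1), (M2) and assertion 1. By assertion 2, every self-diffeomorphism fixes the homology classes of both meridians. ∎

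**Lemma 7.** For distinct $r,s\in\mathbb Q$, there is a block $P$ such that $P(r)$ and $P(s)$ are reversible, but every sign pair of $P$ has $\sigma_{\rm out}=+$.

*Proof.* Exchanging $r$ and $s$ if necessary, assume $r=p/q\ne0$.

**Step 1: a dihedral action.** Write $r$-surgery on the unknot as $V_0\cup V$. Here $V_0$ is the unknot exterior, and $V=D^2\times S^1$ has complex coordinates $(z,w)$.

The slope $0$ on $\partial V$ is a curve $\tau\mapsto(\tau^a,\tau^b)$, where $\gcd(a,b)=1$ and $b=\pm p\neq0$. Reparametrising $V$ changes $a$ by multiples of $b$, so we may assume $a\ge2$. Choose coordinates $(\zeta,\eta)\in D^2\times S^1$ on $V_0$ so that the gluing is a group isomorphism taking $(\tau^a,\tau^b)$ to $(\tau,1)$.

Define
$$h(z,w)=(-z,e^{\pi ib/a}w),\qquad h(\zeta,\eta)=(e^{\pi i/a}\zeta,\eta),$$
and let $c$ be complex conjugation in all coordinates. These maps preserve orientation and generate a dihedral group $G$, with $h$ of order $2a$.

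The circle $O=\{|\zeta|=1/2,\ \eta=1\}$ bounds a disc in $V_0$. The group $G$ acts faithfully on $O$, and each $h^jc$ reverses it.

**Step 2: a $G$-exterior.** Let $d$ be a small round disc centred at $z=1/2$. Remove $d\times S^1$ and $(-d)\times S^1$ from $V$. Fill both new tori with slope $s$, using solid tori $V_+$ and $V_-$ respectively. The action on the tori is affine and preserves labels, so it extends, with $hV_+=V_-$.

Choose coordinates $(z',w')$ on $V_+$ in which its gluing is a group isomorphism. Then $c$ is conjugation, and
$$h^2(z',w')=(\omega^kz',\omega^lw'),\qquad \omega=e^{2\pi i/a}.$$
We have $\gcd(k,l,a)=1$, since $h^2$ has order $a$ on $\partial V_+$.

Replacing $z'$ by $z'w'^e$ replaces $k$ by $k+el$. This is coprime to $a$ whenever $e$ is congruent modulo $a$ to the product of the primes dividing $a$ but not $k$. There are infinitely many such $e$. We may therefore assume that $\gcd(k,a)=1$, and that the slope $u$ of $\{z'=1\}$ is neither $0$ nor $r$. Transport these coordinates to $V_-$ by $h$.

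For a small round disc $d'$ centred at $z'=1/2$, the solid torus $d'\times S^1\subset V_+$ has stabiliser $\langle c\rangle$ and $2a$ disjoint translates. Remove these translates and an invariant neighbourhood of $O$, and call the result $W$. Its boundary consists of the torus $\partial_{\rm out}$ around $O$ and the tori
$$\partial_j=h^j(\partial d'\times S^1),\qquad j\in\mathbb Z/2a.$$
The action preserves slope labels, and $c\,\partial_j=\partial_{-j}$.

Take as meridians the meridian of $O$ and the slopes $\mu_j=\infty$. The action extends over the meridional fillings, and $c$ reverses the core of the filling of $\partial_0$. So $W$ is a $G$-exterior.

**Step 3: an admissible filling.** Let $f$ fill $\partial_1$ with slope $r$, and fill $\partial_j$ with slope $s$ for all $j\ne0,1$.

After the $s$-fillings, what remains of each of $V_\pm$ is a product $T^2\times I$. The $r$-filling then restores $(-d)\times S^1$. So $W(f)$ is the exterior of $O$ in $V_0$, with a collar attached. This is the exterior of a two-component unlink, and the labels on $\partial_0$ are the standard ones. This proves (a).

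For (b), each $\mu_j$ on a filled torus is a nonzero multiple of the core of its filling. It suffices to show that these cores are nonzero in $H_1(V_0)=\mathbb Z$.

- For $j=1$, the core has class $\pm a$.
- For even $j\ne0$, it is homologous to the slope $u$ on $\partial V_0$. This is nonzero because $u\ne0$.
- For odd $j\ne1$, it is homologous to the slope $u$ on the boundary of $(-d)\times S^1$. This is a nonzero multiple of $a$ because $u\ne r$.

**Step 4: the block.** Apply Proposition 4 twice with $\mathcal F=\{f\}$, obtaining a modification $W'$ of $W$ and then a modification $W''$ of $W'$. Put $P=W''(f)$, with $\partial_{\rm in}=\partial_0$. It is a block by (M1), (M2) and assertion 1.

The element $hc$ exchanges $\partial_0$ and $\partial_1$, so it extends over $P(r)$. The element $h^2c$ preserves $\partial_1$, so it extends over $P(s)$. Both act by $-1$ on $\partial_{\rm out}$. Hence $P(r)$ and $P(s)$ are reversible.

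Now let $\Phi$ realise a sign pair of $P$. Proposition 4 provides $g\in G$ and a self-diffeomorphism $\Psi$ of $W'(f)$. In particular, $g$ preserves the kernel of $\pi_1W'\to\pi_1W'(f)$.

This kernel contains no slope on $\partial_0$, because $W'(f)$ has incompressible boundary. On a filled torus it contains only the filling slope, by (b). Since $g$ preserves labels and $r\ne s$, it preserves both $\partial_0$ and $\partial_1$. As $2a\ge4$, this forces $g=1$.

Thus $\Psi$ acts trivially on $H_1(W'(f))$. It fixes the nonzero class of the meridian of $O$, so $\sigma_{\rm out}=+$. ∎

## 5. Adding the slopes $1/k$

For blocks $P$ and $Q$, let $P\cdot Q$ be obtained by gluing $\partial_{\rm out}P$ to $\partial_{\rm in}Q$, exchanging meridians and longitudes. This is again a block. Indeed, $P(\infty)$ is a solid torus that fills $Q$ meridionally, the same holds at the other end, and both remaining longitudes are null-homologous.

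Likewise $P\cdot E(C)$ is the exterior of a knot in $S^3$, with its standard basis on $\partial_{\rm in}P$. We write $\cdot_\varepsilon$ when the gluing map is composed with $\varepsilon=\pm1$.

Since the inner component is unknotted and the linking number is zero, **$P(1/k)$ is the exterior of a knot in $S^3$**, with its standard basis on $\partial_{\rm out}P$.

Let $\mathcal B$ be the exterior of the oriented Borromean rings, with boundary tori $T_1,T_2,T_3$. It is hyperbolic. We need three facts about orientation-preserving symmetries of the rings.

- **(B1)** Any two components can be reversed while the third keeps its orientation. In the model by three perpendicular ellipses, use the half-turns about the coordinate axes.
- **(B2)** Components 1 and 2 can be exchanged, preserving their orientations, while component 3 is reversed. In the three-circle diagram, with all circles oriented anticlockwise, a half-turn about an axis in the plane exchanges 1 and 2 and reverses all three orientations. Compose this with (B1).
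- **(B3)** A symmetry preserving each component reverses an even number of them. This holds because Milnor's invariant $\bar\mu_{123}=\pm1$ changes sign when one component is reversed [Mi].

Non-invertible knots exist [Tr]. For such a knot $C$, let $B_C$ be $\mathcal B$ with $E(C)$ spliced to $T_2$, and set $\partial_{\rm in}=T_1$ and $\partial_{\rm out}=T_3$. This is a block, because the two-component sublinks of the Borromean rings are trivial and both pieces are irreducible with incompressible boundary.

**Lemma 8.**

1. Every sign pair of $B_C$ has $\sigma_{\rm in}=\sigma_{\rm out}$.
2. If $P(t)$ is reversible, or if $P(t)=E(C)$ with its standard basis, then $(P\cdot B_C)(t)$ is reversible.

*Proof.* A diffeomorphism realising a sign pair extends over $S^3$, and by (JSJ) we may assume it preserves $\mathcal B$ and $E(C)$. It preserves the kernels of the maps from $H_1(T_2)$ to the homology of the two sides of $T_2$ in $S^3$. These kernels are spanned by the two basis curves. Since the map preserves orientation, it acts on $H_1(T_2)$ by $\pm1$. The sign is $+$ because $C$ is non-invertible. Assertion 1 now follows from (B3).

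If $P(t)$ is reversible, take the symmetry (B1) with signs $(-,+,-)$ on $(T_1,T_2,T_3)$. Extend it by a reversal of $P(t)$ and the identity of $E(C)$. If $P(t)=E(C)$, extend the symmetry (B2) by exchanging the two copies of $E(C)$. ∎

A *tower* is a block $B_{C_1}\cdots B_{C_l}$ with $l\ge1$ and all $C_i$ non-invertible.

**Lemma 9.** For every block $P$ and every $n$, there is a tower $\Theta$ such that $(P\cdot\Theta)(t)$ is reversible for all $t\in S_n$, and for all $t$ for which $P(t)$ is reversible.

*Proof.* Start with $P'=P\cdot B_{C_1}$, for any non-invertible $C_1$. Consider the slopes $t\in S_n$ in turn. If $P'(t)$ is reversible, do nothing. Otherwise $P'(t)=E(C)$ for a non-invertible knot $C$, and we replace $P'$ by $P'\cdot B_C$. By Lemma 8, this makes the $t$-filling reversible, and all previously reversible fillings stay reversible. ∎

*Proof of Theorems 1 and 3.* For Theorem 1, we may assume $r\ne s$. Let $P_1$ be the block of Lemma 7 and put $e=1$. For Theorem 3, let $P_1$ be the block $A$ of Lemma 6 and choose $e\geq 1$ with $2^e\ge N$. In both cases put $P_2=\dots=P_{e+1}=A$.

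Choose towers $\Theta_1,\dots,\Theta_e$ successively, obtaining $\Theta_i$ by applying Lemma 9 to $P_1\cdot\Theta_1\cdots\Theta_{i-1}\cdot P_i$. Then choose a hyperbolic knot $C$ whose exterior is not a JSJ piece of any $P_i$ or $\Theta_i$. For $\varepsilon\in\{\pm1\}^e$, let $K_\varepsilon$ be the knot with exterior
$$X_\varepsilon=(P_1\cdot\Theta_1)\cdot_{\varepsilon_1}(P_2\cdot\Theta_2)\cdot_{\varepsilon_2}\ \cdots\ (P_e\cdot\Theta_e)\cdot_{\varepsilon_e}\bigl(P_{e+1}\cdot E(C)\bigr).$$

*The surgeries agree.* Let $t\in S_n$, or, for Theorem 1, let $t\in S_n\cup\{r,s\}$. Let $Z_i^\varepsilon$ be the part of $K_\varepsilon(t)$ that is bounded by $\partial_{\rm out}\Theta_i$ and contains the surgery solid torus. Write $Z_i^+$ when all signs are $+$. By the choice of $\Theta_i$, the manifold $Z_i^+$ is reversible.

We show by induction that $Z_i^\varepsilon\cong Z_i^+$ by a map that is the identity on the boundary. For $i=1$ the manifolds are equal. Given such a map for $i$, compose it with a reversal if $\varepsilon_i=-1$. It then extends by the identity over the next bracket in the formula for $X_\varepsilon$. The last step gives $K_\varepsilon(t)\cong K_{(+,\dots,+)}(t)$.

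*The knots are distinct.* Suppose $K_\varepsilon$ and $K_\delta$ are isotopic. Then there is an orientation-preserving diffeomorphism $\Phi:X_\varepsilon\to X_\delta$ that extends over $S^3$.

Regard each tower as a chain of blocks $B_{C'}$. Every gluing torus in the resulting chain is adjacent to a copy of $\mathcal B$ or to $E(C)$, so it is a JSJ torus. Isotope $\Phi$ to respect the JSJ decompositions. It preserves $E(C)$, which is the only piece of its type.

The JSJ tori separating $E(C)$ from the boundary are linearly ordered, and $\Phi$ respects this order. The gluing tori occupy the same positions in both exteriors. Hence $\Phi$ restricts to a self-diffeomorphism of every block in the chain. As in Lemma 8, it acts by $\pm1$ on each boundary torus of each block, since it extends over $S^3$.

By Lemmas 6 and 7, the sign on $\partial_{\rm out}P_i$ is $+$. By Lemma 8, the sign on $\partial_{\rm out}\Theta_i$ is then $+$. By Lemma 6, the sign on $\partial_{\rm in}P_{i+1}$ is also $+$. These last two tori are glued using $\varepsilon_i$ in $X_\varepsilon$ and $\delta_i$ in $X_\delta$, so $\varepsilon_i=\delta_i$ for every $i$.

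Thus the $2^e$ knots $K_\varepsilon$ are pairwise distinct and share the required slopes. ∎
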